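\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\set}[1]{\left\lbrace #1 \right\rbrace}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\cl}{cl}

\title[Almost Representations of Lattices in Products]{Superrigidity of Almost Representations of Lattices in Products of Locally Compact Groups}
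\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the defect of a finite-dimensional uniform almost representation of an irreducible lattice in an arbitrary product of locally compact groups comes from the factors. As a consequence, we characterize Ulam stability for all cocompactly cubulated groups, and for all irreducible lattices in products of two or more simple algebraic groups. The proof adapts an argument from the cocycle rigidity of actions with almost rank one factors.
\end{abstract}

\maketitle

\section{Introduction}

Ulam's stability problem asks when a map between groups which is uniformly close to being multiplicative must be uniformly close to a homomorphism. We study it for maps into the unitary groups $U(n)$, with estimates independent of $n$. Kazhdan \cite{kazhdan} proved that amenable groups are stable in the operator norm. Burger, Ozawa and Thom \cite{bot} proved the same for $SL(d,\Z)$, $d \ge 3$, and observed that a nontrivial quasimorphism is an obstruction. The relation between stability and bounded cohomology is the subject of a problem of Monod \cite[Problem F]{monod-icm}.

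The most general result on lattices is due to Glebsky, Lubotzky, Monod and Rangarajan \cite{glmr}. They proved stability for lattices in semisimple groups with a property called $G(\mc Q_1,\mc Q_2)$, and asked for a complete result in higher rank. Their property requires every simple factor to have rank at least two. With rank one factors, stability was known through bounded generation by unipotent elements, for $SL(2)$ over rings of $S$-integers with infinitely many units \cite{gamm}. Neither method reaches a cocompact lattice in $SL(2,\CC) \times SL(2,\CC)$, or a lattice in a product of non-algebraic groups, such as the simple groups of Burger and Mozes \cite{bmozes2}.

For bounded cohomology, much more is known. Burger and Monod \cite{bmonod} showed that the second bounded cohomology of an irreducible lattice in a product of locally compact groups is the sum of contributions from the factors. Here we prove the corresponding nonlinear statement for almost representations. It needs no structure theory for the factors, and no cocompactness or integrability assumption on the lattice.

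\subsection*{Statement of Results and Scheme of Proof}

The terminology in the following statements is explained in the rest of the introduction. All locally compact groups are assumed second countable.

\begin{theorem}
\label{thm:main}
For each $r$ there exist $\eps_0, C > 0$ with the following property. Let $\Gamma$ be an irreducible lattice in a product $G_1 \times \dots \times G_r$ of locally compact groups, and let $\mu : \Gamma \to U(n)$ be an $\eps$-representation for an admissible norm, with $\eps \le \eps_0$. Then $\mu$ is within $C\eps$ of a standard almost representation built from $C\eps$-splittings of unitary extensions of $G_1,\dots,G_r$.
\end{theorem}

Our first application says that for cubulated groups, quasimorphisms are the only obstruction to stability. This resolves Monod's problem for that class of groups.

\begin{theorem}
\label{thm:cubes}
Let $\Gamma$ act properly and cocompactly on a CAT(0) cube complex. The following are equivalent:
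\begin{enumerate}[(a)]
\item $\Gamma$ is Ulam stable
\item $\Gamma$ is linearly stable
\item every quasimorphism $\Gamma \to \R$ is at bounded distance from a homomorphism.
\end{enumerate}
\end{theorem}

The second treats the question of \cite{glmr} whenever the ambient group has more than one factor, with no restriction on their ranks.

\begin{theorem}
\label{thm:algebraic}
Let $G = G_1 \times \dots \times G_r$, $r \ge 2$, be a product of simple algebraic groups, and let $\Gamma \subset G$ be an irreducible lattice. Let $\wt\Gamma$ be its preimage in the universal central extension $1 \to \Pi \to \wt G \to G \to 1$. The following are equivalent:
\begin{enumerate}[(a)]
\item $\Gamma$ is Ulam stable
\item $\Gamma$ is linearly stable
\item some finite index subgroup of $\Pi$ has trivial image in every finite quotient of $\wt\Gamma$.
\end{enumerate}
In particular, all three hold if no $G_i$ is a real group of Hermitian type.
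\end{theorem}

The guiding idea comes from Vinhage's proof of cocycle rigidity for abelian actions with almost rank one factors \cite{vinhage}. There, the obstruction to solving a cohomological equation is carried by cycles in the individual factors. Since distinct factors commute and the lattice projects densely, the obstruction reduces to a central extension of the ambient group, which is then controlled by passing to commutators as in the Hopf presentation.

We follow this plan in a noncommutative, measurable setting. Kazhdan's averaging (Section \ref{sec:averaging}) turns $\mu$ into an exact cocycle over a product of Poisson boundaries (Section \ref{sec:boundary}). The use of such boundaries is taken from \cite{bmonod}. We then remove the boundaries one at a time (Section \ref{sec:removal}). When the boundary of $G_j$ is removed, $G_j$ no longer acts exactly, but its error can be made to commute with all the other factors. Density of the projection of $\Gamma$ then confines the error to a finite-dimensional algebra, and we obtain an extension of $G_j$ by a compact group. These extensions are analyzed in Section \ref{sec:splitting}.

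\begin{remark}
Condition (c) of Theorem \ref{thm:algebraic} is the conclusion of Deligne's theorem on central extensions which are not residually finite \cite{deligne}. It is expected to hold always, as a consequence of the congruence subgroup property; see \cite{blsw}, where the same issue arises for Frobenius stability. We do not decide it for Hermitian lattices whose congruence kernel is unknown, but the theorem shows that it cannot be avoided. Our results say nothing about lattices in a single simple group.
\end{remark}

\subsection*{Almost Representations}

A norm on $M_n = M_n(\CC)$ is {\it admissible} if it is unitarily invariant and submultiplicative. The operator norm and the Schatten norms are examples. An admissible norm depends only on singular values, and satisfies
\[ \norm{x}_{op} \le \norm{x}, \qquad \norm{axb} \le \norm{a}_{op}\norm{x}\norm{b}_{op}. \]
A map $\mu : \Gamma \to U(n)$ is an {\it $\eps$-representation} if $\norm{\mu(\gamma\gamma') - \mu(\gamma)\mu(\gamma')} \le \eps$ for all $\gamma,\gamma' \in \Gamma$. Distances between maps are always uniform distances.

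\begin{definition}
$\Gamma$ is {\it Ulam stable} if for every $\delta > 0$ there is $\eps > 0$ such that, in the operator norm and in every dimension, each $\eps$-representation is within $\delta$ of a unitary representation. It is {\it linearly stable} if there are $\eps_0,C > 0$ such that, in every admissible norm and every dimension, each $\eps$-representation with $\eps \le \eps_0$ is within $C\eps$ of a unitary representation.
\end{definition}

Linear stability implies Ulam stability. The restriction to finite dimensions is necessary for every group containing a nonabelian free subgroup \cite{bot}.

\subsection*{Lattices in Products}

By an {\it irreducible lattice} in $G = G_1 \times \dots \times G_r$ we mean a group $\Gamma$ with a homomorphism $\gamma \mapsto (\gamma_1,\dots,\gamma_r)$ to $G$, whose kernel is finite and whose image is a lattice with dense projection to each $G_i$. We omit the homomorphism from the notation.

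A {\it simple algebraic group} is the group of $k$-points of a simply connected, absolutely almost simple, isotropic group over a local field $k$. Such a group $H$ has a universal topological central extension $\wt H$. The group $\wt H$ is perfect, and it maps over $H$ to every topological central extension of $H$ by a torus. The kernel of $\wt H \to H$ is finitely generated, and is infinite exactly when $k = \R$ and $H$ is of Hermitian type. For archimedean $k$, $\wt H$ is the universal cover; for the other fields see \cite{moore68,prasad-raghunathan}. For a product we set $\wt G = \prod \wt G_i$.

\begin{example}
Every irreducible lattice in $SL(2,\CC) \times SL(2,\CC)$ or in $SL(2,\Q_p) \times SL(2,\Q_l)$ is linearly stable, by Theorem \ref{thm:algebraic}. The simple groups of \cite{bmozes2} act properly and cocompactly on a product of two trees, and have no unbounded quasimorphisms \cite{bmonod}. They have no nontrivial finite-dimensional representations, so by Theorem \ref{thm:cubes} each of their $\eps$-representations is within $C\eps$ of the trivial one, once $\eps$ is small.
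\end{example}

\subsection*{Unitary Extensions}

Let $\mc A \subset M_n$ be a unital $*$-subalgebra, with unitary group $U(\mc A)$. A {\it unitary extension} of a group $H$ is an exact sequence
\[ 1 \to U(\mc A) \to \wh H \to H \to 1 \]
in which conjugation by each element of $\wh H$ extends to a $*$-automorphism of $\mc A$ preserving the trace $\Tr$ of $M_n$. Such automorphisms preserve singular values. Hence the distance $d(x,y) = \norm{xy^{-1} - 1}$, defined for $x,y$ in a common fiber, is invariant under left and right multiplication.

An {\it $\eps$-splitting} is a section $s : H \to \wh H$ with $d(s(gh),s(g)s(h)) \le \eps$ for all $g,h$. When $H$ is locally compact, we require the extension to be one of locally compact groups, and $\eps$-splittings to be Borel. A {\it splitting} is a homomorphic section, of which we require no regularity. We say that $H$ has {\it stable splittings} if there are $\eps_0,C>0$ such that, for every unitary extension and admissible norm, each $\eps$-splitting with $\eps \le \eps_0$ is within $C\eps$ of a splitting.

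\begin{definition}
Let $\wh G_i$ be a unitary extension of $G_i$ by $U(\mc A_i)$, with an $\eps$-splitting $s_i$, for $1 \le i \le r$. Put
\[ \wh\Gamma = \set{(\gamma,x_1,\dots,x_r) \in \Gamma \times \textstyle\prod \wh G_i : x_i \mbox{ lies over } \gamma_i \mbox{ for all } i}. \]
Let $\sigma : \wh\Gamma \to U(n)$ be a continuous homomorphism which restricts to the inclusion on each $U(\mc A_i)$. The $r\eps$-representation
\[ \gamma \mapsto \sigma(\gamma,s_1(\gamma_1),\dots,s_r(\gamma_r)) \]
is called a {\it standard almost representation} built from the $s_i$.
\end{definition}

Throughout, $x \approx y$ means that the distance from $x$ to $y$ is at most $C\eps$, and $\eps$ is assumed small. The constant $C$ may change from line to line. In the proof of Theorem \ref{thm:main} it depends only on $r$, and afterwards it may depend on the groups. It never depends on $n$, the norm, or the extension.

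\section{Averaging in Unitary Extensions}
\label{sec:averaging}

In this section we record the classical averaging arguments of \cite{kazhdan,bot} in the form we need. The fiber of a unitary extension over $g$ is contained in the vector space of formal products $ax$, where $a \in \mc A$, $x$ lies over $g$, and $(au)x = a(ux)$ for $u \in U(\mc A)$. We put $\norm{ax} = \norm{a}$. Products, adjoints and polar decompositions of such elements are defined using the action of $\wh H$ on $\mc A$.

\begin{lemma}
\label{lem:kazhdan}
Let $H$ be a discrete amenable group or a compact group, and let $\eps \le 1/32$. Every $\eps$-splitting is within $4\eps$ of a continuous splitting.
\end{lemma}

\begin{proof}
Let $m$ be a left invariant mean on $H$, given by Haar measure in the compact case. Given a $\delta$-splitting $s$ with $\delta \le 1/32$, put $F_g(h) = s(gh)s(h)^{-1}$ and $s'(g) = m(F_g)$. Then
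\[ F_{gg'}(h) = F_g(g'h)F_{g'}(h), \qquad \norm{F_g(h) - s(g)} \le \delta, \qquad \norm{F_g(h) - s'(g)} \le 2\delta. \]
By invariance of $m$,
\begin{align*}
s'(gg') - s'(g)s'(g') &= m\big( (F_g(g'\,\cdot) - s'(g))(F_{g'} - s'(g')) \big), \\
1 - s'(g)^*s'(g) &= m\big( (F_g - s'(g))^*(F_g - s'(g)) \big).
\end{align*}
Both have norm at most $4\delta^2$, by submultiplicativity. So the unitary part $s''(g)$ of $s'(g)$ is within $4\delta^2$ of $s'(g)$. Thus $s''$ is a $16\delta^2$-splitting within $2\delta$ of $s$. Since $16\delta^2 \le \delta/2$, iterating gives a splitting within $4\eps$ of the original section. In the compact case all the sections are Borel by Fubini's theorem, and a Borel homomorphism is continuous.
\end{proof}

\begin{lemma}
\label{lem:conjugate}
If two splittings $\rho,\rho'$ are within $\delta \le 1/2$ of each other, then $\rho' = T\rho T^{-1}$ for some $T \in U(\mc A)$ with $\norm{T - 1} \le 4\delta$.
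\end{lemma}

\begin{proof}
The set $\set{\rho'(h)\rho(h)^{-1} : h \in H} \subset \mc A$ is preserved by the maps $a \mapsto \rho'(g)a\rho(g)^{-1}$, which are isometries for the Hilbert--Schmidt norm. Its circumcenter $T_0$ for that norm is therefore fixed by these maps. It lies in the closed convex hull of the set, so $\norm{T_0 - 1} \le \delta$. Hence $T_0$ is invertible and $\norm{1 - |T_0|} \le \norm{1 - T_0^*T_0} \le 3\delta$. Take $T = T_0|T_0|^{-1}$.
\end{proof}

\begin{lemma}
\label{lem:extension}
Let $N$ be a normal subgroup of $H$ such that $H/N$ is amenable as a discrete group. If an $\eps$-splitting $s$ is within $\eps$ of a splitting $\rho_0$ over $N$, then it is within $C\eps$ of a splitting over $H$.
\end{lemma}

\begin{proof}
For $h \in H$, the splitting $v \mapsto s(h)\rho_0(h^{-1}vh)s(h)^{-1}$ over $N$ is within $C\eps$ of $\rho_0$. By Lemma \ref{lem:conjugate}, there is $s'(h) \approx s(h)$ in the normalizer $\wh H'$ of $\rho_0(N)$. Let $\mc A' \subset \mc A$ be the subalgebra fixed by $\rho_0(N)$. Then $\wh H'/\rho_0(N)$ is a unitary extension of $H/N$ by $U(\mc A')$, and the quotient map from $\wh H'$ is an isometric bijection on each fiber.

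Since $s'(hv) \approx s'(h)\rho_0(v)$ for $v \in N$, the image of $s'(h)$ depends only on $hN$, up to an error $C\eps$. A choice of coset representatives therefore gives a $C\eps$-splitting over $H/N$. Correct it by Lemma \ref{lem:kazhdan}, and pull the result back to $\wh H'$.
\end{proof}

\section{The Boundary Cocycle}
\label{sec:boundary}

Fix $\Gamma$, $G$ and $\mu$ as in Theorem \ref{thm:main}. Let $(B_i,\nu_i)$ be the Poisson boundary of a probability measure on $G_i$ equivalent to Haar measure. It is a standard Borel $G_i$-space with a quasi-invariant probability measure. We use two of its properties:
\begin{enumerate}
\item[($\mathfrak B 1$)] the action of $G_i$ on $B_i$ is amenable \cite{zimmer78}
\item[($\mathfrak B 2$)] if $\nu_i(E) > 0$, then $\sup_{g \in G_i} \nu_i(g^{-1}E) = 1$ \cite{jaworski}.
\end{enumerate}
The second holds because the Poisson transform is an isometry of $L^\infty(B_i)$ into $L^\infty(G_i)$. By the first, $G$ acts amenably on $B = \prod B_i$, and hence so does $\Gamma$. Equivalently, there is a conditional expectation $\mathbb E : L^\infty(\Gamma \times B) \to L^\infty(B)$ which is equivariant for the diagonal action of $\Gamma$ \cite{aeg}.

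\begin{proposition}
\label{prop:cocycle}
There is a measurable cocycle $\beta : \Gamma \times B \to U(n)$ with $\norm{\beta(\gamma,\xi) - \mu(\gamma)} \le 4\eps$ for all $\gamma$ and almost all $\xi$.
\end{proposition}

\begin{proof}
Suppose that $\beta(\gamma\gamma',\xi) = \beta(\gamma,\gamma'\xi)\beta(\gamma',\xi)$ holds up to an error $\delta$. For $(h,\xi) \in \Gamma \times B$ put
\[ F_\gamma(h,\xi) = \beta(\gamma h,h^{-1}\xi)\beta(h,h^{-1}\xi)^{-1}. \]
Then $F_{\gamma\gamma'}(h,\xi) = F_\gamma(\gamma'h,\gamma'\xi)F_{\gamma'}(h,\xi)$ and $\norm{F_\gamma(h,\xi) - \beta(\gamma,\xi)} \le \delta$. Applied entrywise, $\mathbb E$ is $L^\infty(B,M_n)$-bilinear. It does not increase the essential supremum of the norm, as one sees by testing against linear functionals. So the computation of Lemma \ref{lem:kazhdan} applies with $\mathbb E$ in place of $m$: the unitary part of $\mathbb E(F_\gamma)$ is within $2\delta$ of $\beta$, and has error at most $16\delta^2$. Iterate, starting from $\beta(\gamma,\xi) = \mu(\gamma)$.
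\end{proof}

\subsection{Oscillation along a Boundary}

For $I \subset \set{1,\dots,r}$, let $\Gamma \times G$ act on $\Omega_I = G \times \prod_{k \in I} B_k$ by
\[ (\gamma,g)\cdot(x,\xi) = (gx\gamma^{-1},g\xi). \]
In particular, $\Gamma$ acts trivially on the boundary coordinates of these spaces. We write $\Omega_j = G \times B_{j+1} \times \dots \times B_r$, so that $\Omega_0 = G \times B$ and $\Omega_r = G$.

\begin{lemma}
\label{lem:oscillation}
Let $i \notin I$, let $a : B_i \times \Omega_I \to M_n$ be bounded and measurable, and put $f(\xi,\eta,\omega) = \norm{a(\xi,\omega) - a(\eta,\omega)}$. Suppose that for every $(\gamma,g) \in \Gamma \times G_i$,
\[ f(\xi,\eta,\omega) \le f(g\xi,g\eta,(\gamma,g)\omega) + \delta \]
almost everywhere. Then $f \le \delta$ almost everywhere.
\end{lemma}

\begin{proof}
Let $D \subset G$ be a Borel fundamental domain for the lattice, and give $W = D \times \prod_{k \in I} B_k$ the product probability measure. Identifying $D$ with $G/\Gamma$, each $g \in G_i$ defines a transformation of $W$, given piecewise by elements $(\gamma,g)$. It preserves the measure, because $i \notin I$. Therefore
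\[ \int_{B_i \times B_i \times W} (f - \delta)_+ \le \iint \norm{a(g\xi,\cdot) - a(g\eta,\cdot)}_{L^1(W)} \, d\nu_i(\xi)\,d\nu_i(\eta). \]
The space $L^1(W,M_n)$ is separable, so there are sets $E \subset B_i$ of positive measure on which $\xi \mapsto a(\xi,\cdot)$ has arbitrarily small oscillation. By ($\mathfrak B 2$), the infimum over $g$ of the right side is zero. Thus $f \le \delta$ over $W$, and countably many choices of $D$ cover $G$.
\end{proof}

The next lemma is the only point in the proof of Theorem \ref{thm:main} where irreducibility enters.

\begin{lemma}
\label{lem:ergodic}
For $1 \le j \le r$, the group $\Gamma \times \prod_{i \ne j} G_i$ acts ergodically on $\Omega_j$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:oscillation} with $\delta = 0$, a bounded invariant function does not depend on the coordinate in $B_i$, for any $i > j$. It is then a function on $G_j$ which is invariant under right translation by the projection of $\Gamma$. This projection is dense, so the function is constant.
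\end{proof}

\subsection{The Group of Lifts}

Let $\Omega = \Omega_j$. A {\it lift} of $t \in \Gamma \times G$ is a pair $(t,b)$, where $b : \Omega \to U(n)$ is measurable and taken modulo null sets. We call $b$ the {\it matrix} of the lift, and compose lifts as the transformations $(\omega,v) \mapsto (t\omega,b(\omega)v)$ of $\Omega \times \CC^n$. With convergence in measure of the matrices, they form a Polish group $\mc U(\Omega)$. This group acts by conjugation on $L^\infty(\Omega,M_n)$, whose unitary elements are the lifts of the identity.

The distance between two lifts of the same element is $\operatorname{ess\,sup} \norm{b - b'}$. It is invariant under left and right multiplication, and an upper bound on it is a closed condition. We write $\bar\mu(\gamma)$ for the lift of $\gamma \in \Gamma$ with constant matrix $\mu(\gamma)$, and $\bar g$ for the lift of $g \in G$ with constant matrix $1$.

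\begin{lemma}
\label{lem:intertwine}
Let $L$ be locally compact, and let $\pi,\pi' : L \to \mc U(\Omega)$ be continuous homomorphisms over the same map $L \to \Gamma \times G$. If they are within $\delta \le 1/2$ of each other, then $\pi' = T\pi T^{-1}$ for a lift $T$ of the identity within $4\delta$ of $1$.
\end{lemma}

\begin{proof}
Let $L_0 \subset L$ be a countable dense subgroup, and let $u_l$ be the matrix of $\pi'(l)\pi(l)^{-1}$. If $b_k,b_k'$ are the matrices of $\pi(k),\pi'(k)$, then $u_{kl}(k\omega) = b_k'(\omega)u_l(\omega)b_k(\omega)^{-1}$. Let $T_0(\omega)$ be the Hilbert--Schmidt circumcenter of $\set{u_l(\omega) : l \in L_0}$. It is measurable in $\omega$, and satisfies $T_0(k\omega) = b_k'(\omega)T_0(\omega)b_k(\omega)^{-1}$ for $k \in L_0$. As in Lemma \ref{lem:conjugate}, its unitary part $T$ is within $4\delta$ of $1$ and intertwines $\pi$ and $\pi'$ on $L_0$. By continuity it does so on $L$.
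\end{proof}

\section{Removal of the Boundaries}
\label{sec:removal}

The cocycle $\beta$ gives an exact action of $\Gamma \times G$ by lifts over $\Omega_0$. We now trade each boundary $B_j$ for a unitary extension of $G_j$.

\subsection{The Main Argument}

\begin{theorem}
\label{thm:key}
For each $0 \le j \le r$ there are unitary extensions $\wh G_i$ of $G_i$ by $U(\mc A_i)$ with $C\eps$-splittings $s_i$, for $i \le j$, and a continuous homomorphism
\[ \pi : \Gamma \times \wh G_1 \times \dots \times \wh G_j \times G_{j+1} \times \dots \times G_r \to \mc U(\Omega_j) \]
over the natural map to $\Gamma \times G$, with the following properties. Here $s_i$ denotes the identity map for $i > j$.
\begin{enumerate}[(i)]
\item $\pi(\gamma) \approx \bar\mu(\gamma)$ for all $\gamma \in \Gamma$, and $\pi(s_i(g)) \approx \bar g$ for all $i$ and all $g \in G_i$.
\item For $i \le j$, the restriction of $\pi$ to $U(\mc A_i)$ extends to a $*$-homomorphism $\iota_i : \mc A_i \to L^\infty(\Omega_j,M_n)$ with $\Tr \iota_i(a)(\omega) = \Tr a$ almost everywhere.
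\end{enumerate}
\end{theorem}

\begin{proof}
For $j = 0$, let $\pi(g) = \bar g$, and let $\pi(\gamma)$ have matrix $(x,\xi) \mapsto \beta(\gamma,x^{-1}\xi)$. The point $x^{-1}\xi$ is unchanged by the action of $G$, and is sent to $\gamma x^{-1}\xi$ by that of $\gamma$. So $\pi$ is a homomorphism, and (i) holds by Proposition \ref{prop:cocycle}.

Suppose that $\pi$ has been constructed for $j - 1$. Write its domain as $G_j \times L$, and write $\Omega_{j-1} = B_j \times \Omega_j$. The group $L$ acts trivially on $B_j$, so we may restrict its action to the slices $\set{\xi} \times \Omega_j$. Precisely, the matrices of $\pi|_L$ have a jointly measurable version, and on almost every slice this agrees almost everywhere on $L$ with a continuous homomorphism $\pi_\xi : L \to \mc U(\Omega_j)$ \cite{moore76}. For each $l \in L$, the restriction of $\pi(l)$ to the slice at $\xi$ is $\pi_\xi(l)$ for almost every $\xi$, since the $l$ with this property form a conull subgroup.

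\smallskip
{\it Step 1: the slices are close to each other.} We claim that for almost every $(\xi,\eta)$,
\begin{equation}
\label{eq:slices}
\pi_\xi(l) \approx \pi_\eta(l) \quad \mbox{for all } l \in L.
\end{equation}
As $L$ is separable and the condition is closed, it is enough to treat one $l$ at a time. Every $l$ is a product of at most $2r$ elements of the forms $\gamma \in \Gamma$, $s_i(g)$ with $i \ne j$, and $k \in U(\mc A_i)$ with $i < j$. For the first two forms, the claim follows from (i).

For the third, let $a = \iota_i(k)$. It commutes with $\pi(\gamma)\pi(g)$ for $(\gamma,g) \in \Gamma \times G_j$, so by (i),
\[ a(g\xi,(\gamma,g)\omega) \approx \mu(\gamma)a(\xi,\omega)\mu(\gamma)^{-1}. \]
Since $\mu(\gamma)$ does not depend on $\xi$, Lemma \ref{lem:oscillation} applies with $\delta = C\eps$. This proves \eqref{eq:slices}.

Choose $\xi_0$ such that \eqref{eq:slices} holds for $(\xi_0,\eta)$ for almost every $\eta$, and put $\pi' = \pi_{\xi_0}$. Each $\iota_i$ is determined by finitely many functions, and $U(\mc A_i)$ is separable, so we may also arrange that $\pi'$ satisfies (ii). Comparing $\pi'(l)$ with $\pi_\eta(l)$ for a typical $\eta$ shows that $\pi'$ satisfies (i) for $\Gamma$ and for every $i \ne j$.

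\smallskip
{\it Step 2: the commutant is finite-dimensional.} Let $\mc A_j \subset L^\infty(\Omega_j,M_n)$ be the $*$-algebra of elements commuting with $\pi'(L)$. For $a \in \mc A_j$ the function $\Tr a(\omega)$ is $L$-invariant, hence constant by Lemma \ref{lem:ergodic}. So the Gram matrix $(\Tr a_p^*a_q)$ of any $n^2 + 1$ elements of $\mc A_j$ is constant and singular, and $\dim \mc A_j \le n^2$. Evaluation at a typical point identifies $\mc A_j$ with a subalgebra of $M_n$, and the inverse $\iota_j$ of this identification satisfies (ii). The singular values of $a(\omega)$ are determined by the traces of the powers of $a^*a$, so the identification preserves norms.

\smallskip
{\it Step 3: the factor $G_j$ lifts to the centralizer.} By \eqref{eq:slices} and Lemma \ref{lem:intertwine}, for almost every $\xi$ there is $T_\xi \approx 1$ with $\pi_\xi = T_\xi\pi'T_\xi^{-1}$. Fix $g \in G_j$, let $b$ be the matrix of $\pi(g)$, and let $c_\xi \in \mc U(\Omega_j)$ be the lift of $g$ with matrix $b(\xi,\cdot)$. Since $G_j$ commutes with $L$, for almost every $\xi$ we have
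\[ c_\xi\pi_\xi(l) = \pi_{g\xi}(l)c_\xi \quad \mbox{for all } l \in L, \]
and $c_\xi \approx \bar g$ by (i). For a typical $\xi$, the element $T_{g\xi}^{-1}c_\xi T_\xi$ is thus a lift of $g$ which commutes with $\pi'(L)$ and is within $C\eps$ of $\bar g$.

Let $\wh G_j$ be the closed subgroup of $\mc U(\Omega_j)$ formed by the lifts of elements of $G_j$ which commute with $\pi'(L)$. We have shown that it maps onto $G_j$, with compact kernel $U(\mc A_j)$. By the open mapping theorem for Polish groups, it is a locally compact extension of $G_j$. Conjugation by $\wh G_j$ preserves $\mc A_j$ and the constant traces, so it is a unitary extension.

The elements of $\wh G_j$ within $C\eps$ of the corresponding $\bar g$ form a closed, hence $\sigma$-compact, set which maps onto $G_j$. It therefore contains the image of a Borel section $s_j$. As $g \mapsto \bar g$ is a homomorphism, $s_j$ is a $3C\eps$-splitting. The homomorphism $(x,l) \mapsto x\pi'(l)$ on $\wh G_j \times L$ completes the induction.
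\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Apply Theorem \ref{thm:key} with $j = r$, and put $s = (s_1,\dots,s_r) : G \to \prod \wh G_i$. The group $\Gamma \times \prod \wh G_i$ acts transitively on $\Omega_r = G$. The stabilizer of the identity is $\wh\Gamma$, and $s$ is a Borel section of the orbit map. By Mackey's description of cocycles over transitive actions \cite[Section 4.2]{zimmer84}, there are a continuous homomorphism $\sigma : \wh\Gamma \to U(n)$ and a measurable map $\phi : G \to U(n)$ such that, for each $l$, the matrix of $\pi(l)$ is
\begin{equation}
\label{eq:mackey}
x \mapsto \phi(lx)\,\sigma\big(s(lx)^{-1}\,l\,s(x)\big)\,\phi(x)^{-1}.
\end{equation}
We use \eqref{eq:mackey} for three kinds of elements.

First let $l = k \in U(\mc A_i)$. For a typical $x$ we get $\sigma(s(x)^{-1}ks(x)) = \phi(x)^{-1}\iota_i(k)(x)\phi(x)$, for all $k$ by continuity. So $\sigma|_{U(\mc A_i)}$ extends to a trace-preserving embedding $\mc A_i \to M_n$, and in particular it preserves distances.

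Next let $l = s(g)$. The matrix of $\pi(l)$ is within $C\eps$ of $1$, and by the previous paragraph so is $\sigma(s(gx)^{-1}s(g)s(x))$. Hence $\phi(gx) \approx \phi(x)$ for every $g$ and almost every $x$. By Fubini's theorem, $\phi$ is almost everywhere within $C\eps$ of a constant unitary. Conjugating $\sigma$ by this constant, we may assume that $\phi \approx 1$.

Finally let $l = \gamma \in \Gamma$. For a typical $x$,
\[ \mu(\gamma) \approx \sigma\big(\gamma,\, s(x\gamma^{-1})^{-1}s(x)\big) \approx \sigma\big(\gamma,s_1(\gamma_1),\dots,s_r(\gamma_r)\big). \]
After identifying each $\mc A_i$ with its image under $\sigma$, the right side is a standard almost representation. \qed

\begin{corollary}
\label{cor:stable}
If every $G_i$ has stable splittings, then every irreducible lattice in $G_1 \times \dots \times G_r$ is linearly stable.
\end{corollary}

\begin{proof}
Choose splittings $\rho_i \approx s_i$. Then $\gamma \mapsto \sigma(\gamma,\rho_1(\gamma_1),\dots,\rho_r(\gamma_r))$ is a representation within $C\eps$ of $\mu$.
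\end{proof}

\section{Splitting of Extensions}
\label{sec:splitting}

It remains to study $\eps$-splittings over a single factor. In the two cases below, the factor is boundedly generated by elements whose lifts centralize $\mc A$, together with compact subgroups. This takes over the role played in \cite{bot} by bounded generation of the lattice.

\subsection{Groups Acting on Trees}

Call a totally disconnected locally compact group $H$ a {\it tree group} if it acts continuously and properly on a locally finite tree $\mc T$ with all degrees at least $3$, and is $2$-transitive on $\partial\mc T$. By \cite[Lemma 3.1.1]{bmozes1}, $2$-transitivity is equivalent to $H$ being noncompact and transitive on $\partial \mc T$. It is also equivalent to each vertex stabilizer being transitive on every sphere about that vertex, and so on $\partial\mc T$.

\begin{lemma}
\label{lem:open-normal}
An open normal subgroup $H_0$ of a tree group $H$ is a tree group for the same action.
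\end{lemma}

\begin{proof}
$H_0$ meets a vertex stabilizer in a subgroup of finite index, so it has finitely many orbits on $\partial\mc T$. These form a partition preserved by the $2$-transitive group $H$, so there is just one. If $H_0$ were compact, its fixed point set would be a nonempty $H$-invariant subtree, hence all of $\mc T$. This contradicts transitivity.
\end{proof}

\begin{proposition}
\label{prop:tree}
Tree groups have stable splittings.
\end{proposition}

\begin{proof}
Let $\set{v,w}$ be an edge and $K_1$ the stabilizer of $v$. Let $K_2$ be the setwise stabilizer of the edge if $H$ inverts it, and the stabilizer of $w$ otherwise. These subgroups are compact and open, and $H = K_1 *_{K_1 \cap K_2} K_2$. Given an $\eps$-splitting $s$, Lemma \ref{lem:kazhdan} gives continuous splittings near $s$ over $K_1$ and $K_2$. By Lemma \ref{lem:conjugate}, a small conjugation makes them agree over $K_1 \cap K_2$. They then extend to a continuous splitting $\rho$ over $H$, with $\rho \approx s$ on $K_1 \cup K_2$. We must show that $\rho \approx s$ everywhere.

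Let $H_0$ be the kernel of the action of $H$ on $\mc A$ through $\rho$. It is open, because $H$ is totally disconnected and $\Aut(\mc A)$ is a Lie group. If $k \in H_0$ fixes a vertex, then $k = hk_0h^{-1}$ with $k_0 \in K_1 \cup K_2$. Writing $s(h) = u\rho(h)$ with $u \in U(\mc A)$, we find
\[ s(k) \approx s(h)\rho(k_0)s(h)^{-1} = u\rho(k)u^{-1} = \rho(k). \]

Now let $g \in H$. If the distance from $v$ to $gv$ is even, Lemma \ref{lem:open-normal} gives $k \in H_0$ which fixes their midpoint and takes $v$ to $gv$, so $g \in kK_1$. If it is odd, then $H$ inverts edges, and the previous case applies to $gk_2$ for an inversion $k_2 \in K_2$. So $g$ is a product of at most three elements on which $s \approx \rho$.
\end{proof}

\subsection{Algebraic Groups and Commutators}

Let $H$ be a simple algebraic group, and let $N^\pm$ be the unipotent radicals of opposite minimal parabolic subgroups. These generate $H$ \cite[Sections I.1.5 and I.2.3]{margulis}, and the word length with respect to $N^+ \cup N^-$ is bounded. Indeed, it is bounded on compact sets by Baire's theorem, and on a cocompact subgroup of a maximal split torus by a computation in $SL(2)$, so the Cartan decomposition gives the claim.

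Fix $a$ in the split torus such that conjugation by $a^{\pm 1}$ contracts $N^\pm$. For $m \ge 1$, every $u \in N^+$ equals $[a^m,v] = a^mva^{-m}v^{-1}$, where $v \in N^+$ is the convergent product $\prod_{k \ge 0} a^{mk}u^{-1}a^{-mk}$. The same holds for $N^-$ and $a^{-1}$. Hence every element of $H$ has a preimage in $\wt H$ whose commutator length $\cl$ is bounded by a constant depending only on $H$.

\begin{proposition}
\label{prop:algebraic}
Let $s$ be an $\eps$-splitting of a unitary extension $\wh H$ of $H$. There is a homomorphism $\rho : \wt H \to \wh H$ over $H$ such that, for every $\tilde g \in \wt H$ with image $g \in H$,
\[ d(\rho(\tilde g),s(g)) \le C\eps\,(1 + \cl(\tilde g)). \]
\end{proposition}

\begin{proof}
Let $Z \subset \wh H$ be the closed subgroup acting trivially on $\mc A$. The group $R = \langle a \rangle N^+$ is solvable. Regarding it as a discrete group, Lemma \ref{lem:kazhdan} gives a splitting $\rho_R \approx s$ over $R$. The image of $\rho_R(R)$ in the compact Lie group $\Aut(\mc A)$ is solvable, hence virtually abelian. So some normal subgroup $R_0 \subset R$ of finite index has abelian image. It contains a power $a^m$. By the formula $u = [a^m,v]$, it contains $N^+$, and then $N^+ \subset [R_0,R_0]$. Thus $\rho_R(N^+) \subset Z$. The same argument applies to $N^-$. By bounded generation, for every $g \in H$ there is $z(g) \in Z$ over $g$ with $z(g) \approx s(g)$.

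In particular, $Z$ is a topological central extension of $H$ by the unitary group of the center of $\mc A$, which is a torus. Let $\rho : \wt H \to Z$ be the homomorphism given by the universal property. The elements $\rho(\tilde g)$ and $z(g)$ differ by a central factor, over which we have no direct control. As in the Hopf presentation used in \cite{vinhage}, this factor disappears in commutators:
\[ \rho([\tilde g,\tilde h]) = [z(g),z(h)] \approx [s(g),s(h)] \approx s([g,h]). \]
Multiplying $\cl(\tilde g)$ estimates of this form proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cubes}}

Here and in the next proof we use that restriction from a locally compact group to a closed subgroup of finite invariant covolume is injective on continuous bounded cohomology \cite[Proposition 8.6.2]{monod-book}. A quasimorphism is called {\it trivial} if it is at bounded distance from a homomorphism.

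That (b) implies (a) is immediate, and (a) implies (c) by \cite[Corollary 3.5]{bot}. Assume (c). By Lemma \ref{lem:kazhdan} we may assume that $\Gamma$ is infinite. We use the following results of Caprace and Sageev \cite[Propositions 2.6 and 3.5, Theorem 6.3]{cs}. After passing to its essential core, the cube complex is a product $Y = Y_1 \times \dots \times Y_r$ of unbounded irreducible complexes, which $\Gamma$ permutes. The finite index normal subgroup $\Gamma_0$ preserving every factor acts on each $Y_i$ with a contracting isometry.

Let $\Gamma^i$ be the stabilizer of the factor $Y_i$. Let $H_i$ and $G_i$ be the closures in $\Aut(Y_i)$ of the images of $\Gamma^i$ and $\Gamma_0$. These groups are totally disconnected, and $G_i$ is an open normal subgroup of finite index in $H_i$. The group $\Gamma_0$ is an irreducible lattice in $G = \prod G_i$. We show that each $G_i$ has stable splittings.

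If $\partial Y_i$ consists of two points, then $G_i$ is two-ended. It therefore has a compact open normal subgroup with infinite cyclic or infinite dihedral quotient (see \cite{ccmt}), and Lemmas \ref{lem:kazhdan} and \ref{lem:extension} apply.

Suppose that $\partial Y_i$ has more than two points. Then $H_i$ fixes none of them. Indeed, a fixed point would be an endpoint of a contracting axis, and so would be at angle $\pi$ from every other point of $\partial Y_i$. But a point of $\partial Y$ fixed by $\Gamma_0$ lies in the boundary of a Euclidean factor of an invariant convex subspace \cite[Corollary 2.7]{ab}, so it is at angle $\pi$ from only one point. We may thus apply the following dichotomy \cite[Theorem 1.8]{cf}, \cite{hamenstadt}: either $H_i$ is $2$-transitive on its limit set $\partial Y_i$, or it has a nontrivial continuous quasimorphism $q$.

In the second case, pull $q$ back to $\Gamma^i$ and transfer it to a quasimorphism of $\Gamma$. On $\Gamma_0$ the transfer is
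\[ \gamma \mapsto \sum_{t} q(t^{-1}\gamma t), \]
where $t$ runs over representatives of $\Gamma/\Gamma^i$. The summands extend to nontrivial continuous quasimorphisms of pairwise distinct factors of $G$. Their sum is nontrivial on $G$, and hence on the lattice $\Gamma_0$. This contradicts (c).

So $H_i$ is $2$-transitive on $\partial Y_i$, and any two boundary points are joined by a contracting geodesic. Then $Y_i$ contains no flat plane, and is hyperbolic by cocompactness. By \cite[Theorem 8.1]{ccmt}, a nonamenable hyperbolic locally compact group which is transitive on its boundary is, modulo a compact normal subgroup, a rank one Lie group or a closed group of automorphisms of a tree which is $2$-transitive at infinity. Being totally disconnected, $H_i$ is a tree group. So is $G_i$ by Lemma \ref{lem:open-normal}, and Proposition \ref{prop:tree} applies.

By Corollary \ref{cor:stable}, $\Gamma_0$ is linearly stable. Lemma \ref{lem:extension}, applied to the unitary extension $U(n) \times \Gamma$ with $N = \Gamma_0$, gives (b). \qed

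\subsection{Proof of Theorem \ref{thm:algebraic}}

Assume (c), and choose $m \ge 1$ so that the $m$th powers in $\Pi$ die in every finite quotient of $\wt\Gamma$. The lattice $\Gamma$ is finitely generated \cite[Section IX.3]{margulis}, hence so is $\wt\Gamma$. Finitely generated linear groups are residually finite, so these powers die in every finite-dimensional representation of $\wt\Gamma$.

Let $\mu$ be an $\eps$-representation of $\Gamma$. Take $\sigma$ and $s_i$ from Theorem \ref{thm:main}, and $\rho_i : \wt G_i \to \wh G_i$ from Proposition \ref{prop:algebraic}. Then $\tau(\tilde\gamma) = \sigma(\gamma,\rho_1(\tilde\gamma_1),\dots,\rho_r(\tilde\gamma_r))$ is a representation of $\wt\Gamma$, and
\[ \norm{\tau(\tilde\gamma) - \mu(\gamma)} \le C\eps\Big(1 + \sum_i \cl(\tilde\gamma_i)\Big). \]
For $z$ in a fixed finite generating set of $\Pi$, we get $\tau(z) \approx 1$. Since $\tau(z)^m = 1$ and $\eps$ is small, $\tau(z) = 1$. So $\tau$ descends to $\Gamma$. Choosing for each $\gamma$ a preimage with all $\cl(\tilde\gamma_i)$ bounded, we conclude that $\tau \approx \mu$. This proves (b), and hence (a).

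Now assume that (c) fails. The characters by which $\Pi$ acts in the finite-dimensional irreducible unitary representations of $\wt\Gamma$ form a group, as one sees from tensor products and duals. This group is infinite, since otherwise the intersection of their kernels would satisfy (c). It therefore contains nontrivial characters arbitrarily close to $1$. These have the form $z \mapsto e^{i\lambda(z)}$, with $\lambda$ a small nonzero linear functional on $\Pi \otimes \R$. Let $\tau$ be a corresponding representation, of dimension $n$.

Because the K\"ahler classes of the Hermitian factors are bounded, there is a continuous quasimorphism $q : \wt G \to \Pi \otimes \R$ with $q(z\tilde g) = z + q(\tilde g)$ for $z \in \Pi$ (see \cite[Section 7]{biw}). Then
\[ \theta(g,h) = \lambda\big(q(\tilde g) + q(\tilde h) - q(\tilde g\tilde h)\big) \]
is a continuous bounded $2$-cocycle on $G$, of size $O(|\lambda|)$. The map $\mu(\gamma) = e^{-i\lambda(q(\tilde\gamma))}\tau(\tilde\gamma)$ is well defined on $\Gamma$, and satisfies $\mu(\gamma\gamma') = e^{i\theta(\gamma,\gamma')}\mu(\gamma)\mu(\gamma')$.

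If $\Gamma$ were Ulam stable, then for small $\lambda$ we would have $\mu(\gamma) = u(\gamma)\pi(\gamma)$, with $\pi$ a representation and $\norm{u(\gamma) - 1}_{op} \le 1/100$. We rule this out by a winding number argument, as in \cite{kazhdan}. We have
\[ u(\gamma\gamma') = e^{i\theta(\gamma,\gamma')}\,u(\gamma)\cdot\pi(\gamma)u(\gamma')\pi(\gamma)^{-1}. \]
On unitaries this close to $1$, the function $\Tr\log$ is conjugation invariant, and it is additive because it is a continuous logarithm of the determinant. So the bounded real function $b(\gamma) = \frac{1}{in}\Tr\log u(\gamma)$ satisfies $\theta(\gamma,\gamma') = b(\gamma\gamma') - b(\gamma) - b(\gamma')$. By injectivity of restriction, the same identity holds on $G$ for some bounded function $b'$. Then $\lambda \circ q + b'$ is a homomorphism from $\wt G$ to $\R$, and it vanishes because $\wt G$ is perfect. Hence $\lambda$ is bounded on $\Pi$, contradicting $\lambda \ne 0$. So (a) fails. \qed

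\begin{thebibliography}{99}

\bibitem{ab} S. Adams and W. Ballmann, \emph{Amenable isometry groups of Hadamard spaces}, Math. Ann. 312 (1998).

\bibitem{aeg} S. Adams, G. Elliott and T. Giordano, \emph{Amenable actions of groups}, Trans. Amer. Math. Soc. 344 (1994).

\bibitem{blsw} U. Bader, A. Lubotzky, R. Sauer and S. Weinberger, \emph{Stability and instability of lattices in semisimple groups}, arXiv:2303.08943.

\bibitem{biw} M. Burger, A. Iozzi and A. Wienhard, \emph{Surface group representations with maximal Toledo invariant}, Ann. of Math. 172 (2010).

\bibitem{bmonod} M. Burger and N. Monod, \emph{Continuous bounded cohomology and applications to rigidity theory}, Geom. Funct. Anal. 12 (2002).

\bibitem{bmozes1} M. Burger and S. Mozes, \emph{Groups acting on trees: from local to global structure}, Publ. Math. IH\'ES 92 (2000).

\bibitem{bmozes2} M. Burger and S. Mozes, \emph{Lattices in product of trees}, Publ. Math. IH\'ES 92 (2000).

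\bibitem{bot} M. Burger, N. Ozawa and A. Thom, \emph{On Ulam stability}, Israel J. Math. 193 (2013).

\bibitem{ccmt} P.-E. Caprace, Y. Cornulier, N. Monod and R. Tessera, \emph{Amenable hyperbolic groups}, J. Eur. Math. Soc. 17 (2015).

\bibitem{cf} P.-E. Caprace and K. Fujiwara, \emph{Rank-one isometries of buildings and quasi-morphisms of Kac--Moody groups}, Geom. Funct. Anal. 19 (2010).

\bibitem{cs} P.-E. Caprace and M. Sageev, \emph{Rank rigidity for CAT(0) cube complexes}, Geom. Funct. Anal. 21 (2011).

\bibitem{deligne} P. Deligne, \emph{Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques}, C. R. Acad. Sci. Paris 287 (1978).

\bibitem{gamm} C. Gamm, \emph{$\eps$-representations of groups and Ulam stability}, thesis, Universit\"at Leipzig, 2011.

\bibitem{glmr} L. Glebsky, A. Lubotzky, N. Monod and B. Rangarajan, \emph{Asymptotic cohomology and uniform stability for lattices in semisimple groups}, arXiv:2301.00476.

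\bibitem{hamenstadt} U. Hamenst\"adt, \emph{Isometry groups of proper CAT(0)-spaces of rank one}, Groups Geom. Dyn. 6 (2012).

\bibitem{jaworski} W. Jaworski, \emph{Strongly approximately transitive group actions, the Choquet--Deny theorem, and polynomial growth}, Pacific J. Math. 165 (1994).

\bibitem{kazhdan} D. Kazhdan, \emph{On $\eps$-representations}, Israel J. Math. 43 (1982).

\bibitem{margulis} G. A. Margulis, \emph{Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.

\bibitem{monod-book} N. Monod, \emph{Continuous Bounded Cohomology of Locally Compact Groups}, Lecture Notes in Math. 1758, Springer, 2001.

\bibitem{monod-icm} N. Monod, \emph{An invitation to bounded cohomology}, Proc. ICM Madrid, Vol. II, 2006.

\bibitem{moore68} C. C. Moore, \emph{Group extensions of $p$-adic and adelic linear groups}, Publ. Math. IH\'ES 35 (1968).

\bibitem{moore76} C. C. Moore, \emph{Group extensions and cohomology for locally compact groups III}, Trans. Amer. Math. Soc. 221 (1976).

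\bibitem{prasad-raghunathan} G. Prasad and M. S. Raghunathan, \emph{Topological central extensions of semi-simple groups over local fields I, II}, Ann. of Math. 119 (1984).

\bibitem{vinhage} K. Vinhage, \emph{Cocycle rigidity of partially hyperbolic abelian actions with almost rank one factors}, arXiv:1610.04943.

\bibitem{zimmer78} R. J. Zimmer, \emph{Amenable ergodic group actions and an application to Poisson boundaries of random walks}, J. Funct. Anal. 27 (1978).

\bibitem{zimmer84} R. J. Zimmer, \emph{Ergodic Theory and Semisimple Groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
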